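# An h-principle for arboreal skeleta

Claude

*Autonomous unpublished manuscript*

**Abstract.** Álvarez-Gavela, Eliashberg and Nadler proved that a Weinstein manifold can be deformed to have a *positive* arboreal skeleton if and only if it is polarizable. We remove the positivity restriction: in every dimension $2n\ge 6$ we give a necessary and sufficient homotopical condition for the existence of an arboreal skeleton. It follows that every Weinstein 6-manifold is arborealizable. It also follows that arborealizability forces $4c_1^2=0$, so the previously proposed criterion, an $(n,n-1)$-polarization, is insufficient in every dimension $2n\geq 8$.

## 1. Introduction

Weinstein manifolds are of finite type, and we pass freely between domains and their completions. Call $W$ *arborealizable* if it is Weinstein homotopic to a structure whose skeleton is an arboreal Lagrangian, possibly with boundary. We use Nadler's singularities [N] as defined in [AGEN, Definition 1.1], with arbitrary signs.

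### Previously known results

* Starkston [St] arborealized all Weinstein 4-manifolds.
* Álvarez-Gavela, Eliashberg and Nadler [AGEN] proved that $W$ admits a positive arboreal skeleton with smooth boundary if and only if $TW$ has a polarization, that is, a field of Lagrangian planes.
* An arborealizable manifold has an $(n,n-1)$-polarization, also called an $\mathcal I$-structure. This notion is due to Pardon. Its necessity is stated in [AGEN, §1.3] and proved by Álvarez-Gavela, Large and Ward [AGLW]. It is no restriction in dimensions $\le 10$ (Galatius; see [Wd, §3]).

It is suggested in [AGEN] that this necessary condition might be sufficient. In [AGLW] it is left open whether arborealizability has any homotopical characterization. Ward [Wd, Question 1.2] asks whether a certain non-polarizable Weinstein 8-manifold, homotopy equivalent to $S^4$, is arborealizable. We settle all three questions.

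### New results

A *stable polarization* of a complex bundle $E$ is a Lagrangian subbundle of some $E\oplus\mathbb C^k$, considered up to adding summands $\mathbb R\subset\mathbb C$.

**Definition.** Let $M$ be a compact smooth manifold, possibly empty, disconnected or with boundary. An *$M$-twisted polarization* of $W$ consists of:

1. a homotopy equivalence $g:W\to X=X'\cup_j(M\times D^2)$, where $X'$ is a finite complex and $j:M\times S^1\to X'$;
2. a complex bundle $E$ on $X$, with stable isomorphisms $g^*E\cong TW$ and $E|_{M\times D^2}\cong TM\otimes\mathbb C$;
3. a stable polarization of $E|_{X'}$ whose pullback by $j$ is, at $(m,e^{i\theta})$,
$$T_mM\oplus\mathbb Re^{i\theta/2}\subset (T_mM\otimes\mathbb C)\oplus\mathbb C .$$

For $M=\varnothing$ this is the hypothesis of [AGEN].

**Theorem A.** *For a connected Weinstein manifold $W^{2n}$ with $n\ge3$, the following are equivalent.*

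*(a) $W$ is arborealizable.*

*(b) $W$ is Weinstein homotopic to a structure whose skeleton is arboreal with smooth boundary.*

*(c) $W$ has an $M$-twisted polarization for some compact manifold $M$ of dimension $n-1$.*

*In particular, arborealizability depends only on $n$ and on the homotopy type of $W$ together with its stable complex tangent bundle.*

Let $\mu:W\to BU\to B(U/O)$ be the obstruction to a stable polarization. Let $\beta:S^2\to B(U/O)$ generate $\pi_2\cong\mathbb Z$.

**Corollary B (existence).**

1. *Every Weinstein 6-manifold is arborealizable.*
2. *Suppose $W^{2n}$ is homotopy equivalent to a finite complex of dimension $d$, and $n\ge\max(3,2d-3)$. Then $W$ is arborealizable if and only if $\mu$ factors through $\beta$ up to homotopy.*
3. *Every Weinstein 8-manifold homotopy equivalent to $S^4$, in particular Ward's, is arborealizable.*

**Corollary C (obstructions).**

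1. *If $W$ is arborealizable, then $\mu$ factors through $\beta$, and $4c_1(W)^2=0$ in $H^4(W;\mathbb Z)$.*
2. *Let $U$ be the complement of a smooth cubic in $\mathbb{CP}^4$. For every $k\geq0$, the manifold $U\times\mathbb C^k$ has an $(n,n-1)$-polarization but is not arborealizable.*
3. *There is a non-arborealizable $W^{12}$ for which $\mu$ factors through $\beta$.*

The proof of (c)⇒(b) uses the absolute and relative theorems of [AGEN], quoted in §2.2. The proof of (a)⇒(c) does not use them, and (b)⇒(a) is trivial.

## 2. Tools

### 2.1 Arboreal Lagrangians

Near an interior point $a$, an arboreal Lagrangian has the form
$$L=\mathbb R^n\cup \mathrm{Cone}(\Lambda_1)\cup\dots\cup \mathrm{Cone}(\Lambda_k)\subset T^*\mathbb R^n .$$
The $\Lambda_i$ are arboreal Legendrian germs, transverse to the fibres and centred at linearly independent covectors $z_i$.

The zero section is the *root* at $a$. It is the only germ of an $n$-manifold through $a$ contained in $L$, and we write $\tau(a)$ for its tangent plane. The cones are the *branches*. All smooth pieces of the $i$-th branch have the same tangent plane $T_i$ at $a$, namely the conormal space of the hyperplane $\ker z_i$.

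The local models are semialgebraic [AGEN1], so $L$ has a canonical Whitney stratification. Its strata are invariant under the local fields $p\,\partial_p$. Hence each stratum lies in the root at each of its points.

A Lagrangian field $\eta$ along $L$ is *positive* if the following hold at every point:

* $\eta$ is transverse to $\tau(a)$ and to all $T_i$;
* in the splitting $\tau(a)\oplus\eta(a)$, each $T_i$ is the graph of a positive semidefinite form.

Positivity is preserved by homotopies through transverse fields. The Lagrangian $L$ is positive exactly when it carries a positive field [AGEN, §4.4].

We also use the following general position statement (cf. [AGEN, §4.4]). If a closed arboreal Legendrian $\Lambda\subset S^*N$ is transverse to the fibres, then after a $C^\infty$-small contact isotopy $N\cup\mathrm{Cone}(\Lambda)$ is arboreal.

### 2.2 Results of [AGEN]

An arboreal Lagrangian is a *building* (an Ac-building in [AGEN]) if its smooth pieces can be ordered so that each is attached only to earlier ones.

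**(A1)** [Theorem 1.5, Remark 1.6(i), §6.4.1] A polarized Weinstein manifold is homotopic to one whose skeleton is a positive arboreal building with smooth boundary. The polarization is homotopic to a positive field.

**(A2)** [§3.3, §4.4.3] Let $\Lambda$ be a closed arboreal building in a symplectic manifold, with a positive field $\eta$. Then a neighbourhood $A$ of $\Lambda$ has a Weinstein structure with skeleton $\Lambda$. It can be taken to be a positive cotangent building for which $\eta$ is positive.

**(A3)** [Remark 1.6(iv), §6.4.2] Let $(V,A)$ be a Weinstein pair with $A$ as in (A2). Suppose $V$ has a polarization which along $A$ is the sum of $\eta$ and a line transverse to the Liouville field. Then, after a homotopy fixed near $A$, the skeleton of the pair is positive arboreal, it ends in a collar on $\Lambda$, and the rest of its boundary is smooth.

### 2.3 Gluing

Write $V\cup_PV'$ for the gluing of Weinstein pairs along a common Weinstein hypersurface $P$; see [Av], [E, §3.1] and [AGEN, §§2.5–2.6]. Up to Weinstein homotopy it depends only on the homotopy classes of the pairs. Topologically it is the homotopy pushout, and its skeleton is the union of the skeleta of the two pairs.

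**(G1)** $V\cup_PV'$ is obtained from $V\sqcup V'$ by attaching one $(k+1)$-handle for each $k$-handle of $P$ [E, §3.1].

**(G2)** Let $Q$ be a Weinstein hypersurface inside the contact neighbourhood $P\times(-\varepsilon,\varepsilon)$ of $P\subset\partial V$, and let $(V',Q)$ be a pair. Then, up to Weinstein homotopy,
$$V\cup_QV'\simeq V\cup_P\big((P\times\mathbb C)\cup_QV'\big).$$
On the right, $V$ is glued along $P\times\{1\}$, and $Q$ lies in the contact neighbourhood of $P\times\{-1\}$.

To see (G2), note that $P\times\mathbb C$ with these two hypersurfaces is the sector $P\times T^*[0,1]$. Gluing it to $(V,P)$ only lengthens a collar, so it returns the pair $(V,P)$. Gluings along disjoint hypersurfaces commute.

### 2.4 Standard h-principles

**(H1)** The map $U(m)/O(m)\to U/O$ is $m$-connected. So a stable polarization of a Weinstein $2m$-manifold destabilizes, also relative to a polarization given along a Weinstein hypersurface.

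**(H2)** Let $(V^{2m},P)$ be a Weinstein pair with $m\ge1$, where $P$ may be empty. Attach finitely many cells of dimension $\le m$ to $V$, and extend $TV$ stably over them. Then the cells and the extension are realized by Weinstein handles attached away from $P$. If $m\ge3$, the critical handles can be attached last, along a loose link.

Indeed, the attaching maps can be pushed into $\partial V$. Since $U(m-1)\to U$ is $(2m-2)$-connected, the stable data give framed formal isotropic immersions. Gromov's h-principle makes them isotropic. Generically they are embedded and miss the skeleton of $P$. Stabilization makes the critical spheres loose without changing their formal immersion class. See [CE, Chapter 7].

**(H3)** A flexible Weinstein structure on a product cobordism of dimension $\ge6$ is homotopic to one without critical points [CE, Corollary 14.2].

### 2.5 Recognizing twisted polarizations

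For a Lagrangian plane $T$ in a Hermitian space, a unit vector $v\in T$, and $u\in\mathbb R/\pi\mathbb Z$, put
$$T[v,u]=(T\cap v^\perp)\oplus\mathbb Re^{iu}v .$$
Suppose $T$ and $u$ vary continuously, and $v$ is defined and continuous where $u\neq0$. Rotating $v$ into an added trivial summand gives a homotopy
$$T[v,u]\oplus\mathbb R\ \simeq\ T\oplus\mathbb Re^{iu}.\tag{1}$$

The Definition makes sense with $(M,TM)$ replaced by a finite complex $K$ with a real bundle $E_K$. We then speak of a *$(K,E_K)$-twisted polarization*.

**Lemma 1.**

*(i) Suppose $W$ is a homotopy pushout of finite complexes $M\leftarrow B\to X_1$, with $TW|_M\cong TM\otimes\mathbb C$ stably. Suppose $TW|_{X_1}$ has a stable polarization that is homotopic over $B$ to $TM\oplus\mathbb Re^{iu}$, for some $u:B\to\mathbb R/\pi\mathbb Z$. Then $W$ has an $M$-twisted polarization.*

*(ii) Suppose $W$ has a $(K,E_K)$-twisted polarization, $r:M\to K$ has a homotopy right inverse, and $TM\cong r^*E_K$ stably. Then $W$ has an $M$-twisted polarization.*

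*(iii) In Theorem A(c), $M$ may be taken closed.*

*Proof.* (i) Map $B$ to $M\times S^1$ using $e^{2iu}$, and let $X'$ be the homotopy pushout of $M\times S^1\leftarrow B\to X_1$.

(ii) Up to homotopy, $K\subset M$ and $r$ is a retraction. Let $B=(K\times S^1)\cup(M\times\{1\})$. Map $B$ to $X_1=X'$ by $j$ on the first piece and by $j(r(\cdot),1)$ on the second. The space $M\times D^2$ deformation retracts onto $(K\times D^2)\cup(M\times\{1\})$. So the homotopy pushout of $M\leftarrow B\to X'$ is $X'\cup(K\times D^2)$, and (i) applies.

(iii) Apply (ii) to the folding map from the double $\partial(M\times[0,1])$ to $M$. ∎

## 3. Necessity: (a)⇒(c)

The idea is that the tangent plane of an arboreal Lagrangian makes large jumps only along a compact smooth piece of it.

Let $L$ be an arboreal skeleton of $W$, so that $L\hookrightarrow W$ is a homotopy equivalence. Fix a compatible Hermitian structure. Assume first that $\partial L=\varnothing$.

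**The manifold $M$.** Give $L$ the finer topology in which the roots are open. The result is a smooth $n$-manifold $N$ with a bijective Lagrangian immersion $N\to L$. The plane of a branch at $a$ is $\tau(a)[v,\varphi]$, where $v$ is the unit vector dual to its covector. We call $\varphi\in(0,\pi)$ the *angle* of the branch.

Fix a small $\delta>0$, depending only on $n$. Let $C$ be the set of points that have a branch with angle in $[\delta,\pi-\delta]$.

The set $C$ is relatively compact in $N$. Indeed, let $a_k\in C$ converge in $L$ to $a$. Suppose infinitely many $a_k$ lie off the root at $a$, in the $i$-th branch. Then all tangent planes at these points converge to the single plane $T_i$, which contradicts $a_k\in C$. So $a_k\to a$ in $N$.

Choose a proper function $\rho:N\to\mathbb R$ that is bounded below, negative on $\overline C$, and has no critical values in $[0,1]$. Put $N_1=\{\rho\le1\}$ and $M=\rho^{-1}(0)$. Then $N_1$ is compact and embedded, and $\rho^{-1}[0,1]\cong M\times[0,1]$.

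**A conical tube.** Patch the local fields $p\,\partial_p$ along a neighbourhood of $N_1$ in $N$ by a partition of unity. The resulting field $Z$ is tangent to the strata of $L$, vanishes on this piece of $N$, and induces the identity on its normal bundle. It is therefore the Euler field of a tubular neighbourhood [BLM, §2]. In this tubular neighbourhood $L$ is conical.

Thus the part of $L$ in a thin closed tube over $N_1$ is
$$\mathcal T=N_1\cup\{tb:\ b\in\mathcal L,\ 0\le t\le1\}.$$
The compact link $\mathcal L$ is the space of pairs consisting of a point of $N_1$ and a branch at that point. It carries continuous functions $v(b)$ and $\varphi(b)$.

Extend $\rho$ to the tube by pullback, and extend the Lagrangian field $T=TN$ by parallel transport. As $t\to0$, the planes $\tau(tb)$ converge uniformly to $T[v(b),\varphi(b)]$. We take the tube so thin that these planes are $\delta$-close for all $t\le1$.

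Put
$$X_0=\mathcal T\cap\{0\le\rho\le1\},\qquad L_{\rm out}=\overline{L\setminus\mathcal T},\qquad X_1=L_{\rm out}\cup(\mathcal T\cap\{\rho\le0\}),$$
and $B=X_0\cap X_1$. For generic $\rho$ the cutting hypersurfaces are transverse to the strata. These sets are then subcomplexes of a triangulation of $L$ [G]. Since $X_0$ deformation retracts onto $M$, the space $L$ is the homotopy pushout of $M\leftarrow B\to X_1$.

**The polarization.** Over $\{0\le\rho\le1\}$, the angle $\varphi$ has a unique representative $\bar\varphi\in(-\delta,\delta)$ modulo $\pi$, and $\bar\varphi$ is continuous. On $B\cup(\mathcal T\cap\{\rho\le0\})$ define
$$u(tb)=\begin{cases}t\varphi(b)&\text{if }\rho\le0,\\ \varphi(b)&\text{if }t=1,\\ t\bar\varphi(b)&\text{if }\rho=1,\end{cases}$$
and set $u=0$ at points of $N_1$. This is a continuous map to $\mathbb R/\pi\mathbb Z$, so $\eta=T[v,u]$ is a continuous Lagrangian field.

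On $L_{\rm out}\cap\mathcal T$ we have $t=1$ or $\rho=1$, and there $\eta$ is $O(\delta)$-close to $\tau$. Since $L_{\rm out}$ misses $C$, the oscillation of $\tau$ at each point of $L_{\rm out}$ is $O(\delta)$. So near each point of $L_{\rm out}$ there is a continuous Lagrangian field that is $O(\delta)$-close to $\tau$ and agrees with $\eta$ where $\eta$ is defined.

Average these local fields, viewed as orthogonal projectors, by a partition of unity, and project back to the Lagrangian Grassmannian. This extends $\eta$ over $X_1$. By (1), Lemma 1(i) applies.

**The case $\partial L\ne\varnothing$.** Patch the coordinates $q$ and the fields $\partial_q$ of the boundary models $L'\times\{q\ge0\}$. This gives a defining function $h$ for $\partial L$. After rescaling, it also gives a field $w$ near $\partial L$ that is tangent to the interior strata and roots and satisfies $w(h)=1$. The flow of $w$ shows that $L\cap\{h\ge\varepsilon\}\simeq L$.

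Run the argument above on this trimmed set. Near $\{h=\varepsilon\}$ replace $Z$ by $Z-Z(h)w$, so that $h$ is constant on the fibres of the tube there. Choose $[0,1]$ to be regular also for $\rho|_{\partial N}$. The only change is that $M$ may have boundary. ∎

## 4. Splitting along a disc

We turn to sufficiency. The first step realizes the decomposition of $X$ symplectically. It is a codimension-two analogue of the splitting of Legendrians in [AGEN, §2].

Regard $T^*S^1\subset\partial\mathbb C^2$ as the ribbon of the standard Legendrian unknot. The corresponding sector is $T^*D^2$.

**Lemma 2.** *Let $n\ge3$, and let $g:W^{2n}\to X'\cup_j(M\times D^2)$ be any map. Then, up to Weinstein homotopy,*
$$W=(F\times\mathbb C^2)\cup_{F\times T^*S^1}W'$$
*for some Weinstein manifold $F^{2n-4}$. Moreover, $g$ is homotopic to the map of pushouts given by maps $g_F:F\to M$, $\ g_F\times\mathrm{id}:F\times S^1\to M\times S^1$, and $g':W'\to X'$.*

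*Proof.* Let $D_r\subset D^2$ be the disc of radius $r$; we shrink $r$ freely. Call a Weinstein manifold $V$ with a map $g$ *split* if it has a closed subset $F\times T^*D_r$ such that:

* the Weinstein structure on this subset is the product structure;
* $g(x,q,p)=(g_F(x),q)$ on it;
* it contains $g^{-1}(M\times\{0\})$.

If $W$ is split, cutting along the boundary of this subset proves the lemma. The empty manifold is split. So it suffices to show that attaching a $k$-handle preserves splitness, up to homotopy of the structure and of the map. Let $S\subset\partial_\infty V$ be the attaching sphere.

*General position.* The part of $\partial_\infty V$ over $D_r$ is the union of two pieces. One is $\partial F\times T^*D_r$, with contact form $\alpha_F+p\,dq$. The other is $\mathrm{Skel}(F)\times S^*D_r$.

Over $q=0$ the second piece has dimension at most $n-1$. So a generic $S$ misses it there, and is transverse to $\{q=0\}$. For small $r$, the part of $S$ over $D_r$ is therefore parametrized as
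$$(y,q)\mapsto(x(y,q),\,q,\,p(y,q)),\qquad y\in\Gamma,$$
where $\Gamma$ is a closed manifold of dimension $k-3$, empty if $k<3$.

The map $x(\cdot,0)$ is an immersion. Indeed, a vector tangent to $S$ with $dx=dq=0$ is symplectically orthogonal to $TS$, and $dq|_{TS}$ is onto, so this vector also has $dp=0$.

Generically $x(\cdot,0)$ is injective, because the condition $q=q'=0$, $x=x'$ on pairs of points has codimension $2n-1>2\dim S$. So we may assume that every $x(\cdot,q)$ is an embedding.

*Straightening.* Choose smooth maps $c_t:D_r\to D_r$, equal to the identity near $\partial D_r$, with $c_0=\mathrm{id}$ and $c_1=0$ near the origin. The maps
$$(y,q)\mapsto\big(x(y,c_t(q)),\ q,\ (d_qc_t)^{\mathsf T}p(y,c_t(q))\big)$$
are embeddings. They pull $\alpha_F+p\,dq$ back to $(\mathrm{id}\times c_t)^*$ of its original pullback, which is zero. So they define an isotopy of $S$ through isotropic spheres.

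After this isotopy, and for smaller $r$, the part of $S$ over $D_r$ is $\Gamma\times D_r$, with $\Gamma\subset\partial F$ isotropic.

*Attaching.* The handle is $T^*D^k\times\mathbb C^{n-k}$, glued along the hypersurface $T^*S\times\mathbb C^{n-k}$. Make the framing independent of $q$ over $D_r$, and apply the relative isotropic neighbourhood theorem. Over $D_r$, this hypersurface and its contact neighbourhood then become products of $T^*D_r$ with the corresponding objects for $T^*\Gamma\times\mathbb C^{n-k}\subset\partial F$.

Make the extension of $g$ over the core $D^k$ transverse to $M\times\{0\}$. The preimage is a framed codimension-two submanifold $H$ with $\partial H=\Gamma$. After a homotopy rel $S$, it has a neighbourhood $H\times D_r$ on which $g=(g_H,q)$. Put
$$F_1=F\cup_{T^*\Gamma\times\mathbb C^{n-k}}(T^*H\times\mathbb C^{n-k}).$$

The part of the new skeleton over $D_r$ is $\mathrm{Skel}(F_1)\times D_r$. Near it, the gluing is the product of $T^*D_r$ with the gluing that defines $F_1$. The Liouville flow extends this germ to $F_1\times T^*D_r$.

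Finally, extend $g$ using a retraction onto $V\cup D^k$ that is a product on this subset and preserves its complement. The result is split. ∎

## 5. A twisted Legendrian

### 5.1 Realizing a skeleton as a front

**Lemma 3.** *Let $G^{2m}$ be Weinstein, with closed arboreal skeleton $Y$ and positive field $\nu$. Let $f:Y\to M^{m+1}$ be a map, and fix a stable isomorphism $TG/\nu\cong f^*TM$. Then a neighbourhood of $Y$ in $(G\times\mathbb R,\lambda_G+ds)$ has a contact embedding into $S^*M$ for which the fibres are positive along $Y$. Its projection to $M$, together with the differential, is homotopic to the given data.*

*Proof.* We make two inductions over the strata of $Y$, in order of dimension. At each step the construction is already done near the lower strata. It remains to extend it along a compact part of a stratum $S$.

First we replace $\nu$ by a $C^0$-close Lagrangian *foliation* near $Y$. The roots along $S$ form a smooth Lagrangian germ $R\supset S$. Choose a Lagrangian field along $R$ that is close to $\nu$ and is tangent to the foliation already constructed. The relative Weinstein neighbourhood theorem extends that foliation as the fibres of a chart $T^*R$, tangent to the chosen field along $R$.

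The resulting foliation is positive. It lifts to a Legendrian foliation $\mathcal F$ near $Y\subset G\times\mathbb R$. The normal bundle of $\mathcal F$ is $(TG/\nu)\oplus\mathbb R$, of rank $m+1>\dim Y$. So the stable isomorphism comes from an actual isomorphism of this bundle with $f^*TM$.

Next we deform this isomorphism to the differential of a submersion $\mathrm{Op}\,Y\to M$ that is locally constant on the leaves. The stratum $S$ is nowhere tangent to $\mathcal F$, so it lies in an $(m+1)$-dimensional transversal $D$. Germs along $S$ of such submersions are the same as germs along $S$ of immersions $D\to M$. Since $S$ has positive codimension in $D$, the relative Smale–Hirsch theorem [EM] gives the extension in the prescribed formal class.

A submersion with Legendrian fibres defines a contact immersion into $S^*M$: send a point to the covector that pulls back to the contact form. Since $2\dim Y<2m+1$, a generic small perturbation of this immersion is injective on $Y$, and hence near $Y$. ∎

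### 5.2 The construction

Let $M$ be closed, and keep the notation of Lemma 3. Shrink $G$ and lift the embedding to a map
$$\iota:G\times(-\varepsilon,\varepsilon)\to T^*M\setminus M,\qquad\iota^*(p\,dq)=\lambda_G+ds .$$
Take $\varepsilon$ so small that the fibres are positive along every $Y_s=\iota(Y\times\{s\})$.

The map $(x,s,\sigma)\mapsto\sigma\,\iota(x,s)$, for $\sigma>0$, gives coordinates on an open cone in $T^*M$. In these coordinates the contact form $p\,dq-dz$ of $J^1M\subset S^*(M\times\mathbb R)$ is
$$\sigma(\lambda_G+ds)-dz.\tag{2}$$

Fix $-\varepsilon<s_1<\dots<s_6<\varepsilon$. Perturb $\iota$ so that $M\cup\bigcup_i\mathrm{Cone}(Y_{s_i})$ is arboreal.

For $i=1,2,3$, choose a smooth arc $\gamma_i(t)=(s(t),\sigma(t))$ from $(s_{2i-1},0)$ to $(s_{2i},0)$, with $\sigma>0$ in its interior. It rises vertically, then has $s'>0$, and then descends vertically. Arrange that the areas $\int_{\gamma_i}\sigma\,ds$ are $1,1,2$.

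Lift the arcs by $dz=\sigma\,ds$ as follows:

* $\gamma_1$ runs from $z=0$ to $z=1$;
* $\gamma_2$ runs from $z=1$ to $z=2$;
* $\gamma_3$ runs from $z=0$ to $z=2$.

With $M_k=\{p=0,\ z=k\}$, put
$$\Lambda=M_0\cup M_1\cup M_2\cup\bigcup_{i=1}^3(Y\times\gamma_i)\ \subset J^1M .$$
This is a triangle whose vertices are copies of $M$ and whose edges are copies of $Y\times[0,1]$.

Near $M_k$, the set $\Lambda$ is the Legendrian lift of the union of $M$ and two of the cones. Elsewhere it is a stabilization of $Y$. So $\Lambda$ is a closed arboreal Legendrian. If $Y$ is a building, then so is $\Lambda$: list the $M_k$ first.

**Lemma 4.** *After a small contact isotopy, $(M\times\mathbb R)\cup\mathrm{Cone}(\Lambda)$ is arboreal.*

*Proof.* By §2.1 it suffices to make each smooth piece of $\Lambda$ immerse into $M$.

For $k=0,1,2$, choose a fibrewise quadratic form $H_k$ on $T^*M$. It should be positive on those $Y_{s_i}$ where an edge starts on $M_k$, and negative on those where an edge ends on $M_k$. Such a form exists at each point of $M$, because the covectors concerned are linearly independent. The conditions are open and convex, so a global $H_k$ exists.

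Take a contact flow which near $z=k$ lifts the Hamiltonian flow with $\dot q=\partial_pH_k$. It fixes each $M_k$.

Let $\Sigma$ be a smooth piece of $Y$, and consider the projection $\Sigma\times\gamma_i\to M$ after flowing for time $\delta$. At $\delta=0$, the derivatives along $\Sigma$ span $\ker\iota(y,s)$, and the $t$-derivative pairs with $\iota(y,s)$ to give $s'(t)$. So the normalized Jacobian is
$$s'(t)+\delta\,d(y,t)+O(\delta^2)$$
for a continuous function $d$.

Where $s'=0$ we have
$$d=\sigma'(t)\,\langle\iota,\partial_pH_k(\iota)\rangle=2\sigma'(t)H_k(\iota(y,s))>0 .$$
Since $s'\ge0$ everywhere, compactness shows that the Jacobian is positive for small $\delta>0$. ∎

The Lagrangian of Lemma 4 need not be positive. The next lemma shows that $\Lambda$ itself is positive, and computes its polarization. We work with the unperturbed $\Lambda$.

Let $\pi:J^1M\to M$ be the projection, and identify the contact distribution with $T(T^*M)=\pi^*TM\otimes\mathbb C$. Define $u:\Lambda\to\mathbb R/\pi\mathbb Z$ to be $0$ on each $M_k$. On $Y\times\gamma_i$, let it be the angle from the vertical line $\mathbb R\partial_\sigma$ to $\mathbb R\gamma_i'$. Along each edge, $u$ goes once around $\mathbb R/\pi\mathbb Z$, in the same direction for all three edges.

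**Lemma 5.** *$\Lambda$ has a positive field $\eta$ that is stably homotopic to $\pi^*TM\oplus\mathbb Re^{iu}$.*

*Proof.* Where $\sigma>0$ there is a symplectic splitting $T(T^*M)=\xi\oplus\langle\partial_s,\partial_\sigma\rangle$, with $\xi=\ker(\lambda_G+ds)$. The vertical field is $\nu_s\oplus\mathbb R\partial_\sigma$, where $\nu_s$ is positive for $Y_s$. The tangent planes of an edge are $T\oplus\mathbb R\gamma_i'$, with $T$ tangent to $Y_s$.

Let $\eta_0$ be the vertical field on each $M_k$, and $\nu_s\oplus\mathbb R\gamma_i'$ on the edges. These definitions agree near the $M_k$. The field $\eta_0$ is transverse to the $M_k$, and it meets every tangent plane of an edge in exactly a line.

Choose a compatible complex structure that is standard near the $M_k$ and respects the splitting on the middle of the edges. By compactness, $\eta=e^{i\theta}\eta_0$ is transverse to all tangent planes of $\Lambda$ for small $\theta\neq0$.

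At points of $M_k$, the branch planes are conormal spaces. The signs of their rank-one forms with respect to $\eta$ are all equal, and are determined by the sign of $\theta$. Choose $\theta$ to make them positive.

On the middle of an edge, the signs are those of $e^{i\theta}\nu_s$ with respect to $Y_s$, so they are positive. By transversality they are constant along the interior of each arc $\{y\}\times\gamma_i$. Hence $\eta$ is positive.

Finally, $\eta\simeq\eta_0$, and the vertical field is homotopic to $\pi^*TM$. Now apply (1). ∎

**The ribbon.** Suppose $Y$ is a building. Choose a hypersurface containing $\Lambda$ and transverse to $\partial_z$: take $\{z=k\}$ near $M_k$, and a graph $z=\zeta_i(s,\sigma)$ along each edge. It is symplectic.

By (A2), a neighbourhood $A$ of $\Lambda$ in this hypersurface has a Weinstein form with skeleton $\Lambda$. This form differs from the restricted contact form by the differential of a function vanishing on $\Lambda$. Shifting $A$ in the $z$-direction by that function makes it a Weinstein hypersurface. We extend $u$ over $A\simeq\Lambda$.

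**The unknot.** Consider the broken Legendrian loop in $(s,\sigma,z)$-space that follows $\gamma_1$ and $\gamma_2$ forwards and $\gamma_3$ backwards, joined by segments in $\{\sigma=0\}$. Its front consists of the graphs of two nondecreasing functions on $[s_1,s_6]$. They meet only at the endpoints.

Round the corners and apply $(s,\sigma,z)\mapsto(s,\sigma+\delta,z+\delta s)$. This gives an arbitrarily close Legendrian knot $\kappa$ in
$$\Omega=\{|s|<\varepsilon,\ \sigma>0\}\subset(\mathbb R^3,\ \sigma\,ds-dz).$$
Its front has two cusps and no crossings, so $\kappa$ is the standard unknot in $\Omega$.

We choose $\kappa$ so that $Y\times\kappa$ lies in the contact neighbourhood of $A$. On $Y\times\kappa$, the map $u$ is homotopic to a map of the factor $\kappa$ with
$$\deg(u|_\kappa)=\pm(1+1-1)=\pm1.\tag{3}$$

## 6. Sufficiency: (c)⇒(b)

Let $g:W\to X=X'\cup_j(M\times D^2)$ be part of a twisted polarization. By Lemma 1(iii) we take $M^{n-1}$ closed. We regard $X$ as the homotopy pushout of $M\leftarrow M\times S^1\to X'$.

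Apply Lemma 2, and put $Q=F\times T^*S^1$. The bundle data give a stable isomorphism $TF\cong g_F^*TM\otimes\mathbb C$.

### Step 1. A front for $F$

By (H2), attach handles to $F$ to obtain $F^+$ such that $g_F$ extends to an $(n-2)$-connected map $g^+:F^+\to M$, and the stable isomorphism extends too. By (H1), $TM$ induces a polarization of $F^+$. By (A1), after a homotopy $F^+$ has a positive arboreal skeleton with smooth boundary, with a positive field $\nu$ in the class of this polarization.

Double $F^+$ along the ribbon of that boundary. The result $G$ has a closed positive building $Y$ as its skeleton.

Near the seam we may take $\nu$ to be the field of cotangent fibres, so $\nu$ doubles as well. The two copies of $TF^+/\nu$ are glued by a reflection in a trivial line. Stably, this reflection extends over the second copy. So the stable isomorphism of $TG/\nu$ with the pullback of $TM$ extends from $F^+$ to $G$.

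Apply Lemma 3 and §5.2 to obtain $\Lambda$, $A$, $u$, $\eta$ and $\kappa$.

Let $V_0$ be the Weinstein manifold underlying $T^*(M\times[-1,3])$. Its skeleton is $M\times[-1,3]$. It is homotopic to $T^*M\times\mathbb C$, so it is subcritical. We regard $A$ as a hypersurface in $\partial V_0$.

### Step 2. Inserting the Legendrian

Move the coordinate $x$ by the Liouville flow of $G$ for time $\log\sigma$. This preserves $Y$ and turns (2) into $\lambda_G+\sigma\,ds-dz$.

After scaling its Liouville form, the domain $F$ has an exact symplectic embedding into any neighbourhood of $Y$ in $G$. Shift $z$ by the primitive of this embedding. We obtain a strict contact embedding of
$$(F\times\Omega_0,\ \lambda_F+\sigma\,ds-dz)$$
arbitrarily close to $Y\times\Omega_0$. Here $\Omega_0\Subset\Omega$ is a region, with $-1<z<3$, in which $\kappa$ shrinks to a small standard unknot.

Embed $Q$ in $\partial V_0$ as the product of $F$ with the ribbon of $\kappa$. By (3), we can parametrize $\kappa$ so that $e^{2iu}$ has degree $+1$ on it. Define
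$$V=V_0\cup_QW'.$$
We apply (G2) to $V$ in two ways.

*First way.* Let $P=F\times\Delta$, where $\Delta\subset\Omega_0$ is a small Liouville disc. Shrinking $\kappa$ moves $Q$ into the contact neighbourhood of $P$, as the product of $F$ with the ribbon of a standard unknot. Since $P\times\mathbb C=F\times\mathbb C^2$, (G2) gives
$$V\simeq V_0\cup_P\big((F\times\mathbb C^2)\cup_QW'\big)=V_0\cup_PW.$$
The handles of $P$ have index at most $n-2$. By (G1),
$$V\text{ is obtained from }W\text{ by attaching handles of index }\le n-1.\tag{4}$$

By the last sentence of Lemma 3, the projection $V_0\to M$ and the stable isomorphism $TV_0\cong TM\otimes\mathbb C$ restrict on $P$ to the given data on $F$, up to homotopy. So $g$ and its bundle isomorphism extend over $V$.

*Second way.* The hypersurface $Q$ lies in the contact neighbourhood of $A$. Hence
$$V\simeq V_0\cup_AW_1,\qquad W_1=(A\times\mathbb C)\cup_QW'.$$
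The map $(\pi,e^{2iu}):A\to M\times S^1$ restricts on $Q$ to $g_F\times\mathrm{id}$, up to homotopy. So $g'$ extends to a map $g_1:W_1\to X'$ equal to $j\circ(\pi,e^{2iu})$ on $A$.

The extended map $V\to X$ is the induced map of pushouts. In particular there is a stable isomorphism $TW_1\cong g_1^*E$ which on $A$ is the standard identification $TA\cong\pi^*TM\otimes\mathbb C$.

Pulling back the polarization of $E|_{X'}$ gives a stable polarization of $W_1$. On $A$ it equals $\pi^*TM\oplus\mathbb Re^{iu}$. By Lemma 5, this is the stable class of the positive field $\eta$.

### Step 3. Cancelling the extra handles

We now cancel the handles in (4), using only cells attached to $W_1$ over which $g_1$ extends. The algebra is Wall's standard argument with stably free kernels [W1].

Let
$$B=(F^+\times S^1)\cup_{F^+\times\{1\}}M,$$
formed with the mapping cylinder of $g^+$. The subsets $Y\times\kappa$ and $M_0$ define a map $B\to A$ that extends $F\times S^1\simeq Q\to A$.

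The composite $B\to M\times S^1$ is homotopic to the obvious map. Since $g^+$ is $(n-2)$-connected, $M\times S^1$ is obtained from $B$, up to homotopy, by attaching cells of dimension $\ge n$.

Put $Z=B\cup_{F\times S^1}W'$. There are maps $Z\to W_1\to X'$, and the homotopy pushouts satisfy
$$M\cup_BZ\simeq M\cup_QW'\simeq V.$$

Attach finitely many cells of dimension $\le n-1$ to $Z$ to obtain an $(n-1)$-connected map $Z_1\to X'$. Put $V_1=M\cup_BZ_1$. The map $V_1\to X$ factors as
$$M\cup_BZ_1\ \longrightarrow\ M\cup_BX'\ \longrightarrow\ M\cup_{M\times S^1}X'=X.$$
The first arrow attaches the cells of $(X',Z_1)$, which have dimension $\geq n$. The second attaches cells of dimension $\ge n+1$.

So $V_1\to X$ is $(n-1)$-connected. As $n\ge3$, it is an isomorphism on fundamental groups. Put $\Pi=\pi_1X$, and take all homology with $\mathbb Z\Pi$ coefficients. The factorization also shows that $H_n(X,V_1)$ is generated by the $n$-cells of $(X',Z_1)$.

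The map $\pi_1Z_1\cong\pi_1X'\to\Pi$ is onto, because $X$ is obtained from $X'$ by attaching cells of dimension $\ge2$. Therefore
$$\pi_n(X',Z_1)\longrightarrow H_n(X,V_1)\cong H_{n-1}(V_1,W)\quad\text{is onto.}\tag{5}$$
The isomorphism in (5) holds because $W\to X$ is a homotopy equivalence.

By (4), $C_*(V_1,W)$ is a finite based free complex in degrees $\le n-1$. Its homology is concentrated in degree $n-1$, so it is stably free.

After wedging $(n-1)$-spheres onto $Z_1$, this homology is free. After wedging on more spheres and changing the basis by an invertible matrix, we may assume that killing the basis by $n$-cells gives zero Whitehead torsion. By (5), these $n$-cells can be attached to $Z_1$ so that the map to $X'$ extends over them.

Transfer all the new cells along $Z\to W_1$. By (H2), realize them as Weinstein handles attached to $W_1$ away from $A$, with the bundle isomorphism extended and the critical handles loose. Call the result $W_2$. It has a stable polarization extending that of $W_1$.

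The manifold $V_2=V_0\cup_AW_2$ is obtained from $W$ by attaching a flexible cobordism. By construction, $W\hookrightarrow V_2$ is a simple homotopy equivalence. Since $n\ge3$, both ends of the cobordism carry its fundamental group, so it is an s-cobordism and hence a product. By (H3), $V_2$ is Weinstein homotopic to $W$.

### Step 4. Conclusion

By (H1) and the end of Step 2, $W_2$ has a polarization which along $A$ is the sum of $\eta$ and a line transverse to the Liouville field. By (A3), we may take the skeleton of $(W_2,A)$ to be arboreal, ending in a collar on $\Lambda$, and with otherwise smooth boundary.

By Lemma 4, after a contact isotopy the skeleton of $(V_0,A)$ is the arboreal Lagrangian $(M\times[-1,3])\cup\mathrm{Cone}(\Lambda)$.

The skeleton of $V_2$ is the union of these two skeleta along $\Lambda$. It is arboreal with smooth boundary. This proves Theorem A. ∎

## 7. Proofs of the corollaries

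**Lemma 6.** *The map $\mu$ factors as $\beta\circ f$ if and only if $W$ has a $(K,E_K)$-twisted polarization for some finite complex $K$. One may take $K$ to be a generic fibre of $f$, on any finite simplicial complex or closed manifold homotopy equivalent to $W$.*

*Proof.* By the fibration $BO\to BU\to B(U/O)$, stable polarizations over a subspace correspond to null-homotopies of $\mu$ over it. Replacing a summand $\mathbb R$ by $\mathbb Re^{i\theta/2}$ changes the null-homotopy by the generator of $\pi_1(U/O)$. The map $\beta$ has null-homotopies over a small disc and over its complement which differ by this same generator.

Given $f$, make it simplicial or smooth. The preimage of a small generic disc is $K\times D^2$, and pulling back the two null-homotopies gives the twisted polarization.

Conversely, a twisted polarization identifies $\mu$ with $\beta\circ f$, where $f:X\to D^2/S^1$ collapses $X'$. ∎

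By Wood's theorem $ku/ko\simeq\Sigma^2ko$, we have $B(U/O)\simeq\Omega^\infty\Sigma^2ko$, with $\beta$ corresponding to the unit. The Hopf class and its square generate $\pi_1ko$ and $\pi_2ko$. So $\beta$ is an isomorphism on $\pi_2$, and is onto on $\pi_3$ and $\pi_4$.

**Proof of C(1).** The factorization follows from §3, which is valid in all dimensions, and Lemma 6.

The bundle $(\det E)^2$ is trivialized over $X'$ by the polarization, and over $M\times D^2$ by $TM$. The two trivializations differ by $e^{i\theta}$. So $2c_1$ is pulled back from $S^2$, and its square vanishes. ∎

**Proof of B(2).** Necessity is C(1). For sufficiency, Lemma 6 gives $K$ with $\dim K\le d-2$, so that $n-1\ge2\dim K$.

In this range, $K$ is homotopy equivalent to a compact $(n-1)$-manifold with any prescribed stable tangent bundle [W2]. To construct it, thicken $K$ cell by cell: the attaching spheres embed by general position, and their stable framings destabilize. Now apply Lemma 1(ii) and Theorem A. ∎

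**Proof of B(1).** The map $\beta$ is 3-connected, so every map from a 3-complex to $B(U/O)$ factors through it. Apply B(2) with $n=d=3$. Here $K$ is a graph and $M$ is a surface thickening it. ∎

**Proof of B(3).** If $\mu$ is null-homotopic, take $M=\varnothing$. Otherwise $\mu=\beta\circ f$, where $f:S^4\to S^2$ is the composite of the Hopf map and its suspension. A generic fibre $K$ of $f$ is a torus. Lemma 6 gives a $(K,E_K)$-twisted polarization in which $X'$ is the exterior of $K$.

Push $K$ into $\partial X'=K\times S^1$ along a Seifert manifold. The resulting map $K\to X'$ is zero on $H_1$ and $H_2$. The polarization pulls back under this map to $E_K\oplus\ell$, for some real line bundle $\ell$. So $E_K\oplus\ell$ has $w_1=w_2=0$ and is stably trivial.

On a torus $\ell\oplus\ell$ is trivial, so $E_K\cong\ell$ stably. This is the stable tangent bundle of the interval bundle $M^3$ of $\ell$. Apply Lemma 1(ii) and Theorem A. ∎

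**Proof of C(2).** Let $h$ be the hyperplane class. By the Lefschetz hyperplane theorem and the Gysin sequence, $h^2$ has order $3$ in $H^4(U;\mathbb Z)$. Since $c_1(U)=5h$, we get $4c_1^2=100h^2\ne0$. So $U\times\mathbb C^k$ is not arborealizable.

On the other hand, $U$ has dimension $8\leq 10$, so it has an $(n,n-1)$-polarization [Wd, §3]. Adding $\mathbb R^k\subset\mathbb C^k$ gives one on $U\times\mathbb C^k$. ∎

**Proof of C(3).** By (H2), there is a Weinstein manifold $W^{12}\simeq S^2\times S^4$ with $TW\cong\ell\oplus(R\otimes\mathbb C)$ stably. Here $\ell$ is a complex line bundle of degree one on $S^2$, and $R$ is a real bundle on $S^4$ with $p_1(R)=2$. The map $\mu$ is pulled back from $S^2$, so it factors through $\beta$. Also
$$\langle 2c_1c_2,[S^2\times S^4]\rangle=\pm4.$$

Suppose $W$ had an $M$-twisted polarization with $\dim M=5$. Let $b\in H_4(M;\mathbb Z)\cong H_6(X,X';\mathbb Z)$ be the image of the fundamental class. Up to sign, $2c_1$ is the image of the Thom class of $M\times D^2$, and $c_2|_M=-p_1(TM)$. Hence $\langle p_1(TM),b\rangle=\pm4$.

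The transfer of $b$ to the orientation cover of $M$ is represented by a closed oriented hypersurface. By the signature theorem, $2\langle p_1(TM),b\rangle$ is three times its signature. This is impossible, since $3\nmid8$. By Theorem A, $W$ is not arborealizable. ∎
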